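# Optimal tails of small generalized breathers for Klein–Gordon equations without parity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small generalized breathers of $u_{tt}=u_{xx}-u+f(u)$ for analytic nonlinearities that need not be odd, including the $\phi^4$ model. We find the asymptotics of the smallest possible tail, with its exact constant. The constant is determined by an explicit Volterra equation. We prove that it is nonzero for generic $f$ and for the cubic Klein–Gordon equation.

## 1. Introduction

Consider
$$u_{tt}=u_{xx}-u+f(u),\qquad f(u)=\sum_{j\ge2}c_ju^j, \tag{1}$$
with $f$ real analytic near $0$. A small *generalized breather* is a time-periodic solution of frequency $\omega=\sqrt{1-\epsilon^2}$ with a localized core of size $\epsilon$ and a much smaller tail.

### Previous results

Lu [1] proved that if $f$ is odd and $c_3>0$, there are generalized breathers with tails $O(e^{-c/\epsilon})$, for an unspecified $c>0$.

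The best result known to me is due to Gomide, Guardia, Seara and Zeng [2], again for odd $f$. They obtain tails $O(e^{-\sqrt2\pi/\epsilon})$. If a Stokes constant $C_{\rm in}(f)$ is nonzero, they show that this is optimal up to an unspecified factor, and they exclude small single-bump breathers. They prove $C_{\rm in}\ne0$ for generic odd $f$, and outside a discrete set in an explicit one-parameter family. For a given $f$ they suggest a computer-assisted proof. Kowalczyk and Martel [5] describe the shape of hypothetical small breathers, but do not estimate tails.

Neither [1] nor [2] covers the $\phi^4$ model about its vacuum, $f=-\frac32u^2-\frac12u^3$. For this model Segur and Kruskal [3] formally predicted a tail of order $e^{-\sqrt3\pi/(2\epsilon)}$; see also [4].

### Notation

Our only hypothesis is
$$\gamma:=3c_3+\tfrac{10}3c_2^2>0 .$$
For odd $f$ this is Lu's hypothesis. For $\phi^4$ we have $\gamma=6$. Put
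$$\alpha=\sqrt{2/\gamma},\qquad S(x)=\epsilon\operatorname{sech}\epsilon x,\qquad d=\frac{\pi}{2\epsilon},\qquad \tau=\omega t .$$
Functions of $\tau\in\mathbb T=\mathbb R/2\pi\mathbb Z$ are always even, and we write $u=\sum_{n\in\mathbb Z}u_ne^{in\tau}$. Equation (1) becomes
$$u_n''+\mu_nu_n=-f(u)_n,\qquad \mu_n=n^2\omega^2-1. \tag{2}$$
This is a locally well-posed evolution in $x$ for $(u,u_x)\in H^1(\mathbb T)\times L^2(\mathbb T)$, and solutions are understood in that sense. Tails are measured in the energy norm
$$\|u(x)\|^2=\sum_n\big(u_n'(x)^2+|\mu_n|\,u_n(x)^2\big).$$
Let $\mathcal G_{\epsilon,\delta}$ be the set of real solutions on $\mathbb R$ that are bounded in $H^1\times L^2$ and satisfy $\sup|u-2\alpha S\cos\tau|\le\delta\epsilon$. They need not be even in $x$.

Take $N=2$. If $f$ is odd, one may take $N=3$ instead. Set
$$\kappa=\sqrt{N^2-1},\qquad k_n=\sqrt{\mu_n}\ \ (|n|\ge2),\qquad k=k_N .$$
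Then $k<\kappa$ and $kd=\kappa d+O(\epsilon)$. Finally, $(a*b)(\xi)=\int_0^\xi a(\xi-s)b(s)\,ds$, taken pointwise in $\tau$, and $Ia=1*a$.

### Results

**Theorem A (the constant).** There is exactly one continuous function $\phi$ on $[0,\kappa)\times\mathbb T$, with only odd harmonics if $N=3$, such that
$$(\xi^2+1-n^2)\phi_n=\Phi_n,\qquad \Phi:=\sum_{j\ge2}c_j\phi^{*j},\qquad \phi_1(\xi)=\alpha+O(\xi^2)\ \text{ as }\xi\to0. \tag{3}$$
The limit $\Theta=\Theta_N(f):=\lim_{\xi\uparrow\kappa}\Phi_N(\xi)$ exists.

**Theorem B (optimal tails).** There is $\delta>0$ such that the following holds for all small $\epsilon$.

(a) There is $u^\epsilon\in\mathcal G_{\epsilon,\delta}$, even in $x$, with $u^\epsilon=2\alpha S\cos\tau+O(\epsilon^2)$ and
$$\limsup_{|x|\to\infty}\|u^\epsilon(x)\|\le\big(\sqrt2\,\pi|\Theta|+o(1)\big)e^{-\kappa\pi/(2\epsilon)} .$$
Also $\limsup_{|x|\to\infty}\|u^\epsilon(x)\|_{H^1}\le Ce^{-\kappa\pi/(2\epsilon)}$. If $f$ is odd, $u^\epsilon$ has only odd harmonics, so it is odd in $t$ after a quarter-period shift.

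(b) Uniformly over all $u\in\mathcal G_{\epsilon,\delta}$,
$$\tfrac12\Big(\liminf_{x\to+\infty}\|u(x)\|+\liminf_{x\to-\infty}\|u(x)\|\Big)\ge\big(\sqrt2\,\pi|\Theta|-o(1)\big)e^{-\kappa\pi/(2\epsilon)} .$$

(c) Uniformly for $\epsilon^{-3}\le|x|\le\epsilon e^{\kappa d}$, in the norm $\|\cdot\|$,
$$u^\epsilon=e^{-\kappa\pi/(2\epsilon)}\Big(-\frac{2\pi\Theta}{\kappa}\sin (k|x|)\cos N\tau+o(1)\Big).$$

**Theorem C (nonvanishing).**

(a) If $f=c_3u^3$ with $c_3>0$, then $\alpha/5<\Theta_3<2\alpha$.

(b) Let $\mathcal F_r$ be the Banach space of real $f$ with $\sum|c_j|r^j<\infty$. Then $\Theta_2$ is real analytic on $\{\gamma>0\}\subset\mathcal F_r$ and nonzero on an open dense subset. The same holds within the polynomials of degree at most $\nu$, for large $\nu$. It holds for $\Theta_3$ within the odd polynomials of degree at most $\nu$, for every $\nu\ge3$.

**Corollary D.** For $u_{tt}=u_{xx}-u+\frac13u^3$ one has $C_{\rm in}\neq0$. Hence the conditional theorem of [2] applies to this equation: it has no small single-bump breathers of any frequency, in the sense of [2, Theorem 1.2].

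### What is new

1. Oddness is removed. In particular, the $\phi^4$ model has generalized breathers with the Segur–Kruskal tail bound $O(e^{-\sqrt3\pi/(2\epsilon)})$, and this exponent is optimal for generic $f$.
2. The upper and lower bounds have the same leading constant. This is new also for odd $f$.
3. The constant is characterized by (3), and it is proved nonzero for the cubic equation without a computer.

I do not prove that $\Theta_2\ne0$ for the $\phi^4$ model itself, although the numerics of [3] indicate it. Multi-bump solutions are not treated.

Continuation towards the complex singularity follows [2,3]. Passing to a Volterra equation in the wavenumber is a formal method of Akylas and Yang [6], made rigorous here. Confining the tail by energy goes back to [1,7,8]. Results of [2] are used only in Corollary D.

## 2. A decaying solution in a complex domain

In Sections 2–4 the coefficients $c_j$ may be complex, with $f$ in a small neighbourhood of a given real element of $\mathcal F_r$. All bounds are uniform there. If $N=3$, then $f$ is odd and we use only odd harmonics.

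Let $R$ be large, and let $\epsilon$ be small in terms of $R$. Constants $C$ never depend on $\epsilon$. They do not depend on $R$ until $R$ is fixed in Lemma 3. Set
$$\ell=d-R,\qquad D=\{x:\operatorname{Re}x\ge0,\ |\operatorname{Im}x|\le \ell+\operatorname{Re}x\},$$
$$\rho=|S|,\qquad \sigma=\epsilon+\rho,\qquad w=\rho^2\sigma^2,\qquad \mathrm r(x)=\min_\pm|x\mp id| .$$
"Holomorphic on $D$" includes continuity up to the boundary.

On $D$ we have $\rho\asymp\sigma\asymp1/\mathrm r$ if $\operatorname{Re}x\le1/\epsilon$, and $\rho\asymp\epsilon e^{-\epsilon\operatorname{Re}x}$ otherwise. Hence
$$\sigma\le C/R,\qquad \rho\sigma^j\le C\,\mathrm r^{-1-j}\quad(j=0,1,2). \tag{4}$$
From $S'^2=\epsilon^2S^2-S^4$ and $S''=\epsilon^2S-2S^3$ we get $|S'|\le\rho\sigma$ and $|S''|\le2\rho\sigma^2$. Since $D$ is convex,
$$\rho(x')/\rho(x),\ \ \sigma(x')/\sigma(x)\ \le\ e^{C|x-x'|/R}. \tag{5}$$
Let $\mathcal L=\partial_x^2-\epsilon^2+6S^2$.

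**Lemma 1.** There are linear operators $G_n$ on holomorphic functions on $D$ with the following properties.

(i) If $|n|\ge2$ and $|h|\le w$, then $z=G_nh$ solves $z''+\mu_nz=h$, and $n^2|z|+|n||z'|\le Cw$.

(ii) If $|h|\le\sigma w$, or if $h\in\{\epsilon^2S^2,S^4\}$, then $z=G_0h$ solves $z''-z=h$ with $z'(0)=0$, and $|z|+|z'|\le Cw$.

(iii) If $|h|\le\rho w$, then $z=G_1h$ solves $\mathcal Lz=h$ with $z'(0)=0$, and $|z^{(j)}|\le C\rho\sigma^{2+j}$ for $j\le2$.

*Proof.* (i) Put
$$G_nh(x)=\frac1{2ik_n}\sum_\pm\pm\int_0^{\infty e^{\pm i\pi/4}}e^{\pm ik_ns}h(x+s)\,ds .$$
The rays stay in $D$, and the kernels have modulus $e^{-k_n|s|/\sqrt2}$. The bounds follow from (5).

(ii) Put
$$G_0h(x)=-\frac12\Big(\int_x^{x+\infty}e^{x-s}h\,ds+\int_0^xe^{s-x}h\,ds+e^{-x}\int_0^\infty e^{-s}h\,ds\Big).$$
Write $x=i\eta+x'$ with $|\eta|\le\ell$ and $|\arg x'|\le\pi/4$. In the middle integral follow the segments $[0,i\eta]$ and $[i\eta,x]$.

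On the first segment $\sigma w\asymp(d-|s|)^{-5}$, so its contribution is at most $Ce^{-\operatorname{Re}x}w(i\eta)\le Cw(x)$. The third term has the same bound, since $w(0)\le w(i\eta)$. On the remaining paths the kernel decays exponentially and (5) applies. The derivative consists of the same three terms with different signs.

For the two special functions, use $G_0h=-h+G_0h''$ and $|h''|\le C\sigma^2w$.

(iii) Use the variable $X=\epsilon x$ and write $\mathsf s=\operatorname{sech}X$. We must solve $z''-z+6\mathsf s^2z=h$ for $|h|\le|\mathsf s|^3(1+|\mathsf s|)^2$, with $|z^{(j)}|\le C|\mathsf s|(1+|\mathsf s|)^{2+j}$. The functions
$$\zeta_1=\mathsf s',\qquad \zeta_2=\tfrac32(X\mathsf s)'-\tfrac12\cosh X$$
solve the homogeneous equation. They are odd and even respectively, with Wronskian $1$. Put
$$z=\zeta_2\int_{X+\infty}^X\zeta_1h-\zeta_1\int_0^X\zeta_2h, \tag{6}$$
along straight paths. Then $z'(0)=0$. Away from the poles $X_\pm=\pm i\pi/2$, the bounds follow from $|\zeta_1|\le Ce^{-\operatorname{Re}X}$ and $|\zeta_2|\le Ce^{\operatorname{Re}X}$.

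Near $X_\pm$ let $Y=X-X_\pm$. The solution $\zeta_\pm=\zeta_2-\frac32X_\pm\zeta_1$ is holomorphic at $X_\pm$. The indicial roots there are $-2$ and $3$, so $\zeta_\pm=O(Y^3)$. We have
$$z=\zeta_\pm\int_{X+\infty}^X\zeta_1h-\zeta_1\int_0^X\zeta_\pm h-\tfrac32X_\pm\zeta_1\int_0^\infty\zeta_1h .$$
On both paths from $X$, the distance to the pole is comparable to $|Y|$ plus the distance from $X$. Since $h=O(Y^{-5})$ and $\zeta_1=O(Y^{-2})$, we get $z=O(Y^{-3})$ and $z'=O(Y^{-4})$. The equation then bounds $z''$. ∎

Define
$$q=c_2\big(2-\tfrac23\cos2\tau\big),\qquad P(A)=2A\cos\tau+A^2q+A^3\big(\tfrac16c_2^2-\tfrac14c_3\big)\cos3\tau .$$
Direct calculation gives
$$(\partial_\tau^2+1)q=4c_2\cos^2\tau,\qquad \big(4c_2q\cos\tau+8c_3\cos^3\tau\big)_1=\gamma, \tag{7}$$
$$f(P(A))-(\partial_\tau^2+1)P(A)=2\gamma A^3\cos\tau+O(A^4). \tag{8}$$
Replacing $A$ by $-A$ shifts $\tau$ by $\pi$. So the $n$-th harmonic of (8) has the parity of $n$ as a function of $A$.

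**Proposition 2.** For large $R$ there is a solution $p$ of (2), holomorphic on $D$, with $p_0'(0)=p_1'(0)=0$ and
$$p=2\alpha S\cos\tau+\alpha^2S^2q+O(\rho\sigma^2),$$
$$|p_n|\le \frac{C\rho}{1+n^2},\qquad \|p_x-2\alpha S'\cos\tau\|_{L^2}\le C\rho\sigma^2 .$$
It depends holomorphically on $f$, and it is real for real $f$ and $x$. If $f$ is odd, it has only odd harmonics.

*Proof.* Seek $p=P(A)+b$, with $A=\alpha S+a$ and $b_{\pm1}=0$. As $\gamma\alpha^2=2$, equation (2) reads
$$\mathcal La=h_1:=-\big(f(p)_1-\gamma A^3\big)-\gamma(3\alpha Sa^2+a^3),$$
$$b_n''+\mu_nb_n=h_n:=-\big(f(p)+(\partial_x^2-\omega^2\partial_\tau^2-1)P(A)\big)_n\qquad(|n|\ne1).$$
Use the norms
$$|a|_*=\max_{j\le2}\sup_D\frac{|a^{(j)}|}{\rho\sigma^{2+j}},\qquad |b|_*=\sup_{D\times\mathbb T}\frac{|b|}{w},$$
and the map
$$\mathcal T(a,b)=\Big(G_1h_1,\ \sum_{|n|\ne1}G_nh_n\,e^{in\tau}\Big).$$

At $(a,b)=0$, (8) and parity give $h_1=O(\rho^5)$, and $h_n=O(w)$ uniformly in $n$. Moreover $h_0$ is a linear combination of $\epsilon^2S^2$ and $S^4$, plus $O(\rho^6)$. By Lemma 1, $\mathcal T(0)$ is bounded independently of $R$.

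On a ball of radius $K$, take $R$ so large that $K\sigma\le1$. Then $|a|\le\rho\sigma$, $|b|\le\rho^2\sigma$ and $|A^{(j)}|\le C\rho\sigma^j$. Also $f'(p)=4c_2A\cos\tau+O(\rho^2)$. The derivatives of the $h_n$ in a direction $(\dot a,\dot b)$ therefore satisfy
$$|\dot h_1|\le C\rho w\,(\sigma|\dot a|_*+|\dot b|_*),$$
$$|\dot h_n|\le C\sigma w\,(|\dot a|_*+|\dot b|_*)\quad(|n|\ge2),$$
$$|\dot h_0|\le C\sigma^2w\,(|\dot a|_*+|\dot b|_*),$$
with $C$ independent of $K$. The last bound uses $(\dot b\cos\tau)_0=0$. This cancellation compensates for the loss of one factor $\sigma$ in Lemma 1(ii).

Thus, for some $C_0\ge1$, the two components of the derivative of $\mathcal T$ are bounded by
$$C_0(R^{-1}|\dot a|_*+|\dot b|_*)\qquad\text{and}\qquad C_0R^{-1}(|\dot a|_*+|\dot b|_*).$$
Use the norm $|a|_*+4C_0|b|_*$, and let $K$ be twice the bound for $\mathcal T(0)$. For large $R$, $\mathcal T$ is a $\frac12$-contraction of the ball of radius $K$.

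The estimates for the fixed point follow from Lemma 1. Holomorphic dependence, reality and parity are preserved by the iteration. ∎

## 3. An exponential estimate on the imaginary axis

For $F$ holomorphic on $D$ and $0\le\eta\le\ell$, put
$$W_F(\eta)=\frac{F(i\eta)-F(-i\eta)}{2i},\qquad y=d-\eta\in[R,d].$$
Write $W=W_p$ and $H=W_{f(p)}$.

**Lemma 3.** For a sufficiently large fixed $R$,
$$|W|\le Ce^{-ky},\qquad |H_N|\le Cy^{-2}e^{-ky},\qquad |p_n'(0)|\le C|n|^{-1}\epsilon\, e^{-kd}\quad(|n|>N).$$

*Proof.* We have
$$W_n''-\mu_nW_n=H_n,\qquad W_n(0)=0,\qquad W_n'(0)=p_n'(0).$$
Since $S$ is even and $S(i\eta)\asymp1/y$, the mean value formula gives
$$H=\big(4c_2\alpha S(i\eta)\cos\tau+O(y^{-2})\big)W. \tag{9}$$
Let $M=\sup e^{ky}|W|$, which is finite. Then $|H|\le CMy^{-1}e^{-ky}$.

For $|n|\le1$ the Cauchy data vanish and $\mu_n<0$. Therefore
$$|W_n(\eta)|\le\int_0^\eta(\eta-s)|H_n(s)|\,ds\le CMy^{-1}e^{-ky}.$$
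For $|n|\ge N$, the Dirichlet Green function on $[0,\ell]$ gives
$$|W_n(\eta)|\le e^{-k_n(y-R)}|W_n(\ell)|+\frac1{2k_n}\int_0^\ell e^{-k_n|\eta-s|}|H_n(s)|\,ds, \tag{10}$$
and $|W_n(\ell)|\le Cn^{-2}$.

If $|n|>N$, then $k_n-k\ge c|n|$. Using $y/y'\le1+|y-y'|$, we see that (10) is at most $n^{-2}(C_R+CM)y^{-1}e^{-ky}$. Hence
$$\sum_{|n|\ne N}|W_n|\le(C_R+CM)\,y^{-1}e^{-ky}.$$
The leading term of (9) couples the harmonic $N$ only to $N\pm1$. So
$$|H_N|\le(C_R+CM)\,y^{-2}e^{-ky}.$$
Inserting this in (10) gives $|W_N|\le(C_R+CM/R)e^{-ky}$. Altogether $M\le C_R+CM/R$. Fixing $R$ large proves the first two bounds.

The third follows from
$$W_n'(0)=\frac{k_nW_n(\ell)}{\sinh k_n\ell}-\int_0^\ell\frac{\sinh k_n(\ell-s)}{\sinh k_n\ell}H_n(s)\,ds,$$
together with $|H_n|\le Cy^{-1}e^{-ky}$ and $k_n-k\ge c|n|$. ∎

## 4. The Volterra equation

We prove Theorem A together with the following statement.

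**Proposition 4.** In $L^2(\mathbb T)$,
$$p_x(0,\cdot)=e^{-\kappa d}\big(2\pi\Theta\cos N\tau+o(1)\big).$$

### Uniqueness for (3)

Write $z^\perp=z-2z_1\cos\tau$. On any $[0,\xi_1]$ with $\xi_1<\kappa$, the multipliers $(\xi^2+1-n^2)^{-1}$ of the admitted harmonics $|n|\ne1$ are uniformly summable. By (7), every solution of (3) therefore satisfies
$$\phi=2\alpha\cos\tau+\alpha^2\xi q+O(\xi^2).$$
The difference $z$ of two solutions obeys $(\xi^2+1-n^2)z_n=(B*z)_n$, where $B$ is continuous and
$$B=4c_2\alpha\cos\tau+\alpha^2\xi\,(2c_2q+12c_3\cos^2\tau)+O(\xi^2).$$
Let $K=\sup_{0<\xi\le\xi_0}|z_1|/\xi^2$, which is finite. Gronwall's inequality gives $z^\perp=O(K\xi^3)$ on $[0,\xi_0]$, and then $z^\perp=2\alpha q\,Iz_1+O(K\xi^4)$. By (7), the first harmonic of the equation becomes
$$\xi^2z_1=3\gamma\alpha^2I^2z_1+O(K\xi^5)=6I^2z_1+O(K\xi^5).$$
Thus $K\le(\frac12+C\xi_0)K$, and $z=0$ near $0$. On $[\xi_0,\xi_1]$ the multiplier for $|n|=1$ is bounded as well. Gronwall's inequality then gives $z\equiv0$.

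### A rescaled Fourier transform

For $F=O(\rho)$ holomorphic on $D$, put
$$\hat F(\xi)=\frac1\pi\int_0^\infty F(x)\cos\xi x\,dx,\qquad F^\sharp(\xi)=e^{\xi d}\hat F(\xi).$$
Since $\hat F$ is the Fourier transform of $F(|x|)$,
$$(FG)^\sharp(\xi)=\int_{\mathbb R}F^\sharp(\xi-s)G^\sharp(s)\,ds. \tag{11}$$
One has $S^\sharp=(1+e^{-2\xi d})^{-1}$. Equation (2) transforms into
$$(\xi^2-\mu_n)p_n^\sharp=f(p)_n^\sharp-\pi^{-1}e^{\xi d}p_n'(0). \tag{12}$$
Split the cosine into exponentials and deform the two contours. For $\xi\ge0$ and $R\le T\le d$ this gives
$$\pi F^\sharp(\xi)=-\int_T^de^{\xi y}W_F(d-y)\,dy+\frac12\sum_\pm e^{\xi T\pm i\pi/4}\int_0^\infty e^{\xi se^{\pm3\pi i/4}}F\big(\pm i(d-T)+se^{\pm i\pi/4}\big)\,ds. \tag{13}$$
On these rays $\mathrm r\ge c(T+s)$.

### Compactness

Fix $\xi_1<\kappa$. Let $F$ be $p-2\alpha S\cos\tau$, or $f(p)$, or $p^j$ with $j\ge2$. Then $|W_F|\le Ce^{-ky}$ by Lemma 3, and $|F|\le C(T+s)^{-2}$ on the rays by (4). By (13) with $T=R$, the functions $F^\sharp$ are bounded and equicontinuous in $\xi\in[0,\xi_1]$, uniformly in $\tau$ and $\epsilon$.

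Because $|H_N|\le Cy^{-2}e^{-ky}$, the functions $f(p)^\sharp_N$ are bounded and equicontinuous on the whole interval $[0,k]$. Taking $\xi=k$ in (12) gives
$$p_N'(0)=\pi e^{-kd}f(p)_N^\sharp(k)=O(e^{-kd}). \tag{14}$$
So the last term of (12) tends to $0$ on $[0,\xi_1]$, and $|p_n^\sharp|\le Cn^{-2}$ there for $|n|\ge N$.

By Arzelà–Ascoli, every sequence $\epsilon\to0$ has a subsequence along which $p^\sharp\to\phi$ pointwise for $0<\xi<\kappa$, boundedly on each $(0,\xi_1]$. The limit $\phi$ is continuous on $[0,\kappa)\times\mathbb T$.

### Identification of the limit

Fix $0<\xi<\kappa$ and let $F=p^j$, $j\ge1$. For $s\ge\xi$, (13) gives
$$|\hat F(s)|\le C_\xi e^{-s\ell}+C\int_0^\ell e^{-s\eta-k(d-\eta)}\,d\eta .$$
By Minkowski's inequality,
$$e^{\xi d}\|\hat F\|_{L^2(\xi,\infty)}\le C_\xi+C\int_0^\ell\eta^{-1/2}e^{-(k-\xi)(d-\eta)}\,d\eta\le C_\xi' .$$
By Plancherel, $\|\hat F\|_{L^2(\mathbb R)}=O(\sqrt\epsilon)$. For powers of $p$, the part of (11) outside $0\le s\le\xi$ is therefore $O(\sqrt\epsilon)$, by Cauchy–Schwarz. Induction gives $(p^j)^\sharp\to\phi^{*j}$.

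The remainder $\sum_{j>J}c_jp^j$ obeys the bounds used for compactness, with a constant that tends to $0$ as $J\to\infty$. Hence $f(p)^\sharp\to\Phi$, and (12) gives the equation in (3).

For the normalization, apply (13) to $F=p_1-\alpha S=O(\mathrm r^{-3})$ with $T=1/\xi$. For small $\xi$ this gives $|\phi_1(\xi)-\alpha|\le C\xi^2+Ce^{-1/\xi}$.

So $\phi$ solves (3). By uniqueness, the convergence holds without passing to subsequences. Equicontinuity on $[0,k]$ shows that $\Phi_N$ is uniformly continuous on $[0,\kappa)$ and that $f(p)_N^\sharp(k)\to\Theta$. Together with (14) and Lemma 3, this proves Theorem A and Proposition 4. ∎

## 5. Proof of Theorem B

Now $f$ and $x$ are real, and all harmonics are admitted. Extend $p$ evenly to $x<0$. By Proposition 4,
$$\Delta:=\Big(\sum_np_n'(0+)^2\Big)^{1/2}=\big(\sqrt2\,\pi|\Theta|+o(1)\big)e^{-\kappa d}. \tag{15}$$
Away from $x=0$, the function $u=p+v$ solves (2) exactly when
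$$v_n''+\mu_nv_n=-g_n,\qquad g=f(p+v)-f(p). \tag{16}$$
Put
$$e(x)^2=\sum_{|n|\ge2}(v_n'^2+\mu_nv_n^2),\qquad m=\sup e .$$

**Lemma 5.** There is $\theta_0>0$ such that the following holds for $\epsilon\le\theta\le\theta_0$. Let $J=\mathbb R$, or $J=[-L,L]$ with $L\ge2/\epsilon$. Suppose that:

- $v$ solves (16) on $J\setminus\{0\}$, is bounded in $H^1\times L^2$, and $|v|\le\theta\epsilon$;
- $v_0,v_1\in C^1(J)$ and $v_1'(0)=0$;
- $v_0=v_1=0$ at $\pm L$, if $J$ is bounded.

Then
$$|v_0|+|v_0'|+\epsilon|v_1|+|v_1'|\le C\theta m, \tag{17}$$
$$|e(x)^2-e(x')^2|\le C\theta m^2\qquad\text{whenever }xx'>0. \tag{18}$$
The same holds for the linearized equation, in which $g=f'(p)v$.

*Proof.* Let $M$ be $m$ plus the supremum of the left side of (17), and let $A=\alpha S$. Then $|v^\perp|\le CM$ and $|v|\le CM/\epsilon$. Proposition 2 gives
$$g=\big(4c_2A\cos\tau+A^2(2c_2q+12c_3\cos^2\tau)+c_2v+O(\theta\epsilon^2)\big)v .$$
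Since $(\cos^2\tau)_1=0$,
$$|(v^2)_1|\le C\sup|v|\,\sup|v^\perp| . \tag{19}$$
Consequently
$$g_0=4c_2Av_1+O(\theta M),\qquad g_2=2c_2Av_1+O(\theta M),$$
$$g_1=2c_2A(v_0+v_2)+\big(\tfrac{10}3c_2^2+9c_3\big)A^2v_1+O(\theta\epsilon M).$$

*The zeroth harmonic.* The function $\tilde z=v_0-4c_2Av_1$ is bounded, is $C^1$, and vanishes on $\partial J$. Since $(Av_1)''=O(\epsilon^2M)$, it satisfies $\tilde z''-\tilde z=O(\theta M)$. So $|\tilde z|+|\tilde z'|\le C\theta M$.

*The first harmonic.* Put $z=v_1-2c_2Av_2/\mu_2$. We have $\mu_2=3+O(\epsilon^2)$ and $v_0=4c_2Av_1+O(\theta M)$. Therefore
$$z''=\epsilon^2v_1-\Big(\big(8+\tfrac{10}3-\tfrac43\big)c_2^2+9c_3\Big)A^2v_1+O(\theta\epsilon M).$$
The bracket equals $3\gamma$, and $3\gamma A^2=6S^2$. Hence $\mathcal Lz=O(\theta\epsilon M)$. Also $z'(0\pm)$ and $z(\pm L)$ are $O(\epsilon M)$.

On each half of $J$,
$$\epsilon|z|+|z'|\le C\big(\epsilon^{-1}\sup|\mathcal Lz|+|z'(0\pm)|+\epsilon|z(\pm L)|\big),$$
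with the last term omitted if $J=\mathbb R$. To see this, use (6), with its first integral starting at $\epsilon L$, as a particular solution. The coefficient of $\zeta_1$ is fixed by $z'(0\pm)$. The coefficient of $\zeta_2$ vanishes if $J=\mathbb R$. Otherwise it is fixed by $z(\pm L)$, and $|\zeta_2(X)|\ge\frac12\cosh X$ for $X\ge2$.

So the left side of (17) is at most $C\theta M$. For small $\theta_0$ this gives $M\le2m$, and (17) follows.

*The energy.* Let $F'=f$, let $\langle\cdot\rangle$ be the mean over $\tau$, and put
$$E=\tfrac12\sum_n(v_n'^2+\mu_nv_n^2)+\big\langle F(p+v)-F(p)-f(p)v\big\rangle .$$
For $x\neq0$, the energy identity for (16) gives
$$E'=\langle(g-f'(p)v)\,p_x\rangle .$$
By (17), $|v|\le C\theta m/\epsilon$ and $|v^\perp|\le Cm$. So $|(v^2)_1|\le C\theta m^2/\epsilon$ by (19). Also $|\langle v^3\rangle|\le C\sup v^2\,\sup|v^\perp|\le C\theta m^2$.

The last term of $E$ equals
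$$2c_2A(v^2)_1+\tfrac13c_2\langle v^3\rangle+O(\epsilon^2\sup v^2)=O(\theta m^2).$$
Hence $2E=e^2+O(\theta m^2)$. Likewise
$$E'=2c_2A'(v^2)_1+O(\epsilon^2S\sup v^2)=O(\theta Sm^2).$$
Since $\int_{\mathbb R}S=\pi$, (18) follows.

For the linearized equation, use $\frac12\langle f'(p)v^2\rangle$ in $E$ and delete the terms of higher order in $v$. ∎

We decrease $\theta_0$ so that $C\theta_0\le\frac12$ in (18).

### Existence: part (a)

Fix $L\ge2/\epsilon$. For $s\in[0,1]$ and $\lambda\in\mathbb R^2$, solve (16) for $x\ge0$ with
$$v(0)=\lambda_0+2\lambda_1\cos\tau,\qquad v_x(0)=-s\,p_x(0+).$$
Let $\mathcal O\subset[0,1]\times\mathbb R^2$ be the set where $v$ exists on $[0,L]$ and $|v|<\epsilon^2$. It is bounded and relatively open. Define the $C^1$ map $\Psi(s,\lambda)=(v_0(L),v_1(L))$ on $\mathcal O$.

At a zero of $\Psi$, the even extension of $v$ satisfies Lemma 5 with $\theta=\epsilon$, and $e(0+)=s\Delta$. Hence on $[0,L]$
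$$\|v(x)\|=(1+O(\epsilon))\,s\Delta,\qquad \|(v,v_x)\|_{H^1\times L^2}\le Cs\Delta\ll\epsilon^2, \tag{20}$$
with constants independent of $L$. By (20) and continuous dependence, the zero set of $\Psi$ is a compact subset of $\mathcal O$. The Brouwer degree of $\Psi(s,\cdot)$ is therefore independent of $s$.

At $s=0$ the only zero is $\lambda=0$. It is nondegenerate by the linearized form of Lemma 5. So the degree is $\pm1$, and there is a zero $\lambda^L$ at $s=1$.

Let $L\to\infty$ along a sequence for which $\lambda^L$ converges. The limiting solution exists on $[0,\infty)$ and satisfies (20) with $s=1$. The function $u^\epsilon=p+v$ has $u_x^\epsilon(0)=0$, so its even extension solves (2) on $\mathbb R$. Since $p$ decays, (15) and (20) prove (a).

If $f$ is odd, carry out this argument in the invariant space of odd harmonics, using only $\lambda_1$ and $v_1(L)$.

### The lower bound: part (b)

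Let $u\in\mathcal G_{\epsilon,\delta}$ and $T_\pm=\liminf_{x\to\pm\infty}\|u(x)\|$. We may assume $T_\pm\le\epsilon^4$, since otherwise (b) is trivial.

The function $u_1$ attains its maximum at a point $x_0$ with $|\epsilon x_0|\le C\sqrt\delta$. For small $\delta$, the function $v=u(\cdot+x_0)-p$ satisfies Lemma 5 on $\mathbb R$ with $\theta=\theta_0$. By (18),
$$e(x)^2\le T_\pm^2+C\theta m^2\qquad(\pm x>0).$$
So $m\le2\max T_\pm$, and $|v|\le Cm/\epsilon\le\epsilon^2$. We may therefore take $\theta=\epsilon$, which gives
$$e(0+)+e(0-)\le(1+C\sqrt\epsilon)(T_++T_-).$$
On the other hand, $v_x$ jumps by $-2p_x(0+)$ at $0$, and this jump has only harmonics $|n|\ge2$. Hence $e(0+)+e(0-)\ge2\Delta$. With (15), this proves (b).

### The shape of the tail: part (c)

For the solution of part (a), $g=4c_2Av\cos\tau+O(\epsilon S\Delta+\Delta^2)$. Put
$$z=v_N+\sum_{n=N\pm1}\frac{2c_2A\,v_n}{\mu_N-\mu_n}.$$
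Then
$$z''+k^2z=O(\epsilon S\Delta+\Delta^2),\qquad z(0)=O(\epsilon\Delta),\qquad z'(0)=-p_N'(0+)+O(\epsilon\Delta).$$
So for $0\le x\le\epsilon e^{\kappa d}$,
$$v_N=-k^{-1}p_N'(0+)\sin kx+O(\epsilon\Delta)\quad\text{in }C^1 .$$
By (20) and Proposition 4, the harmonics $\pm N$ account for $\|v\|^2$ up to $o(e^{-2\kappa d})$. Finally, $\|p(x)\|=O(e^{-1/\epsilon^2})$ for $x\ge\epsilon^{-3}$. This proves (c). ∎

## 6. Nonvanishing of the constant

### Proof of Theorem C(a)

By scaling, $\Theta_3/\alpha$ does not depend on $c_3$. Take $c_3=\frac23$, so that $\alpha=1$. Put $\xi=\sqrt8\,s$, and take convolutions in $s\in[0,1)$. Then (3) becomes
$$\Big(s^2-\frac{n^2-1}8\Big)\phi_n=Z_n,\qquad Z=\tfrac23\phi^{*3},\qquad \Theta_3=8Z_3(1-).$$
Write
$$\phi=2\cos\tau+\psi,\qquad Y=I^2\psi,\qquad E=4\cos\tau\,I(\psi*\psi)+\tfrac23\psi^{*3}.$$
Then $Z=\frac{s^2}3(2\cos\tau)^3+2(2\cos\tau)^2Y+E$. Define $\beta(s)$ by $Z_3=\frac13s^2-\beta s^4$, and let $\Sigma=\sum_{n\ge5}|\psi_n|$. The equations give
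$$\begin{aligned}
s^2\psi_1&=6Y_1+2Y_3+E_1,\\
-\beta s^4&=2Y_1+4Y_3+2Y_5+E_3,\\
-\psi_3&=\frac{s^2/3-\beta s^4}{1-s^2},\\
2\Sigma&\le2|Y_3|+8I^2\Sigma+\sum_{n\ge5}|E_n| .
\end{aligned} \tag{21}$$
We claim that on $(0,1)$
$$\frac1{20}\le-\frac{\psi_1}{s^2}\le\frac3{10},\qquad \frac1{12}\le\beta\le\frac13,\qquad \frac{\Sigma}{s^4}\le\frac19 . \tag{22}$$
All three quantities are continuous, so we argue by continuity.

*Small $s$.* We have $\psi=O(s^2)$, so $E=O(s^6)$ and $\psi_3=-s^2/3+O(s^4)$. The equations for $n\ge5$ give $\Sigma=s^4/54+O(s^6)$. The function $z=\psi_1+s^2/9$ satisfies $s^2z=6I^2z+O(s^6)$. As in the uniqueness proof, this yields $z=O(s^4)$. The three quantities in (22) therefore tend to $\frac19$, $\frac7{54}$ and $\frac1{54}$, and (22) holds near $0$.

*Improvement.* Assume (22) on $(0,s_0]$, and put $h=s^2/(1-s^2)$. Since $h(st)\le s^2h(t)$,
$$I^2h\le s^4\int_0^1\frac{t^2\,dt}{1+t}=\big(\ln2-\tfrac12\big)s^4,$$
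$$h*h\le s^5\int_0^1\frac{t(1-t)\,dt}{(1+t)(2-t)}\le\frac{s^5}{12},$$
$$h^{*3}\le\frac{s^8}{12}\int_0^1t^2(1-t)^4\,dt=\frac{s^8}{1260}.$$
By (21) and (22), $\frac13s^2\le-\psi_3\le\frac1{12}s^2+\frac14h\le\frac13h$. Since $\frac1{144}+\frac14(\ln2-\frac12)<\frac1{18}$, we obtain
$$\frac1{36}\le-\frac{Y_3}{s^4}\le\frac1{18},\qquad \frac1{240}\le-\frac{Y_1}{s^4}\le\frac1{40},\qquad |Y_5|\le I^2\Sigma\le\frac{s^4}{270}.$$
Next,
$$\sum_{n\in\mathbb Z}|\psi_n|\le2\big(\tfrac3{10}+\tfrac13+\tfrac19\big)h\le\tfrac32h,$$
$$\sum_{n\in\mathbb Z}\psi_n^2\le2\big(\tfrac9{100}+\tfrac19+\tfrac1{81}\big)h^2\le0.43\,h^2 .$$
Use Cauchy–Schwarz for a single harmonic of $\psi*\psi$. Use the $\ell^1$ bound and the symmetry $n\mapsto-n$ for the other terms. This gives
$$|E_n|\le\Big(\frac{4\cdot0.43}{72}+\frac1{1120}\Big)s^4<\frac{s^4}{40},$$
$$\sum_{n\ge1}|E_n|\le\Big(\frac1{16}+\frac1{1120}\Big)s^4<0.064\,s^4 .$$
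Substituting in (21), we find
$$\frac1{18}=\frac1{40}+\frac1{18}-\frac1{40}\le-\frac{\psi_1}{s^2}\le\frac3{20}+\frac19+\frac1{40}<0.287,$$
$$0.087<\frac1{120}+\frac19-\frac1{135}-\frac1{40}\le\beta\le\frac1{20}+\frac29+\frac1{135}+\frac1{40}<0.305,$$
$$\frac{\Sigma}{s^4}\le\frac12\Big(\frac19+\frac8{270}+0.064\Big)<0.103 .$$
These bounds strictly improve (22), so they hold on all of $(0,1)$. Hence
$$\Theta_3=8\big(\tfrac13-\beta(1-)\big)\in[0.22,\,1.98].\qquad∎$$

### Proof of Theorem C(b)

By Sections 2–4, the quantities $\phi(\xi,\tau)$, $\Phi_N(\xi)$ and $\Theta$ are pointwise limits of locally uniformly bounded holomorphic functions of $f$. They are therefore holomorphic in $f$. The bound on $\Phi_N(\xi)$ is uniform for $\xi<\kappa$, so the limit $\xi\uparrow\kappa$ commutes with differentiation in $f$.

The set $\{\gamma>0\}$ is connected in each of the spaces considered. It suffices to show that $\Theta$ is not identically zero there. For $\Theta_3$ this is part (a).

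For $\Theta_2$, take $f=\frac23u^3+\lambda u^\nu$ with $\nu$ even and large. At $\lambda=0$, uniqueness shows that $\phi$ is the solution of part (a). It has only odd harmonics, and $|\phi-2\cos\tau|\le C\xi^2$ on $[0,\sqrt3]$.

Let $\chi$ and $X$ be the even-harmonic parts of $\partial_\lambda\phi$ and $\partial_\lambda\Phi$ at $\lambda=0$. Then
$$(\xi^2+1-n^2)\chi_n=X_n,\qquad X=\phi^{*\nu}+2\phi^{*2}*\chi .$$
Write $|\cdot|$ for the supremum over $\tau$. We have $|\chi(s)|\le C|X(s)|/(\sqrt3-s)$ and $|\phi^{*2}(\xi-s)|\le C(\xi-s)$. Hence
$$|X-\phi^{*\nu}|\le C\,I|X|,$$
with $C$ independent of $\nu$.

Put $b_\nu=2^\nu\xi^{\nu-1}/(\nu-1)!$. The binomial expansion gives
$$|\phi^{*\nu}-b_\nu\cos^\nu\tau|\le\sum_{j\ge1}\binom\nu j2^{\nu}C^j\frac{\xi^{\nu+2j-1}}{(\nu+2j-1)!}\le b_\nu\big(e^{C\xi^2/\nu}-1\big).$$
Since $Ib_\nu=\xi b_\nu/\nu$, Gronwall's inequality gives $X=b_\nu\big(\cos^\nu\tau+O(1/\nu)\big)$, uniformly on $[0,\sqrt3)$. But
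$$(\cos^\nu\tau)_2=2^{-\nu}\binom{\nu}{\nu/2+1}\sim\sqrt{\frac2{\pi\nu}} .$$
So $\partial_\lambda\Theta_2=X_2(\sqrt3-)\neq0$ for large $\nu$. ∎

### Proof of Corollary D

We use [2, Theorem 1.3(2)] for frequencies just below $1$. It provides solutions $u^s$ and $u^u$, odd in $t$, that decay exponentially as $x\to+\infty$ and $x\to-\infty$ respectively. They are close to $2\alpha S\sin\omega t$, and are normalized so that the first harmonic has its critical point at $x=0$. At $x=0$ they satisfy
$$|-\partial_t^2-1|^{1/2}(u^u-u^s)+i\partial_x(u^u-u^s)=\big(4\sqrt2\,C_{\rm in}\sin3\omega t+o(1)\big)e^{-\sqrt2\pi/\epsilon}.$$
The small parameter of [2] is $\epsilon/\omega$, which changes only the $o(1)$ term.

Among functions odd in $t$, the stable manifold of $0$ is one-dimensional. With the normalization, this gives
$$u^s(x,t)=u^u(-x,t)=p(x,\omega t-\pi/2)\qquad(x\ge0).$$
By Proposition 4, $C_{\rm in}$ is a nonzero constant multiple of $\Theta_3$. Theorem C(a) then gives $C_{\rm in}\ne0$. By [2, Theorems 1.2–1.4], this is the only condition needed for their nonexistence conclusion. ∎

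## References

1. N. Lu, *Small generalized breathers with exponentially small tails for Klein–Gordon equations*, J. Differential Equations 256 (2014); arXiv:1307.6387.
2. O. M. L. Gomide, M. Guardia, T. M. Seara, C. Zeng, *On small breathers of nonlinear Klein–Gordon equations via exponentially small homoclinic splitting*, Invent. Math. (2025), 661–777; arXiv:2107.14566. Theorem numbers refer to the arXiv version.
3. H. Segur, M. D. Kruskal, *Nonexistence of small-amplitude breather solutions in $\phi^4$ theory*, Phys. Rev. Lett. 58 (1987), 747–750.
4. G. Fodor, P. Forgács, Z. Horváth, M. Mezei, *Computation of the radiation amplitude of oscillons*, Phys. Rev. D 79 (2009), 065002.
5. M. Kowalczyk, Y. Martel, *Asymptotic analysis of small energy breathers for the nonlinear Klein–Gordon equation*, arXiv:2511.20553.
6. T. R. Akylas, T.-S. Yang, *On short-scale oscillatory tails of long-wave disturbances*, Stud. Appl. Math. 94 (1995).
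7. M. D. Groves, G. Schneider, *Modulating pulse solutions for a class of nonlinear wave equations*, Comm. Math. Phys. 219 (2001).
8. J. Shatah, C. Zeng, *Orbits homoclinic to centre manifolds of conservative PDEs*, Nonlinearity 16 (2003).
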